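\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{remarks}{Remarks}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Hyp}{Hyp}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Int}{int}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}

\title{The Smale conjecture for hyperbolic 3-orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

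\begin{abstract}
The diffeomorphism group of a finite-volume hyperbolic 3-orbifold has the weak
homotopy type of its isometry group, and its space of hyperbolic metrics is
weakly contractible. Nothing is assumed about orientability or the singular set.
The main new step is that the concordance group of the projective plane is
contractible.
\end{abstract}

\maketitle

The rigidity theorem of Mostow and Prasad \cite{Mo}, \cite{Pr} applies to every
lattice in $\Isom(\HH^3)$, and determines the hyperbolic structure of the
quotient up to homotopy. One would like to know that the structure is determined
up to isotopy, and that this remains true in families. For torsion-free lattices
the answer is known. Waldhausen \cite{W}, Hatcher \cite{H1}, \cite{H2} and Ivanov
\cite{I} settled the Haken case. Gabai \cite{G1}, \cite{G2} showed that if a
closed orientable hyperbolic 3-manifold $N$ has a tube of radius $(\log 3)/2$
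about a closed geodesic, then $N$ is topologically rigid, homotopic
homeomorphisms of $N$ are isotopic, and its hyperbolic metrics form a path
connected space. Gabai, Meyerhoff and N.~Thurston \cite{GMT} removed the tube
hypothesis. Gabai \cite{G3} then proved that this space of metrics is
contractible, or equivalently that $\Isom(N)\to\Diff(N)$ is a homotopy
equivalence, and Bamler and Kleiner \cite{BK1} gave a second proof by Ricci flow.
Less is known in the presence of torsion. By Boileau, Leeb and Porti \cite{BLP}
and Dinkelbach and Leeb \cite{DL}, a finite group acting smoothly on $N$
preserves some hyperbolic metric, but these results do not describe the space of
all such metrics. For orientable spherical orbifolds, the $\pi_0$ part of the
analogous problem was solved in \cite{CZ} and \cite{MSe}. We prove the full
statement for every hyperbolic lattice.

\begin{theorem}\label{main}
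Let $\cO$ be a connected, complete hyperbolic $3$-orbifold of finite volume.
\begin{enumerate}
\item[(i)] The inclusion $\Isom(\cO)\to\Diff(\cO)$ is a weak homotopy
equivalence.
\item[(ii)] Homotopic diffeomorphisms of $\cO$ are isotopic.
\item[(iii)] The space $\Hyp(\cO)$ of complete finite-volume hyperbolic metrics
on $\cO$ is weakly contractible.
\end{enumerate}
If $\cO$ is closed, the words ``weak'' and ``weakly'' may be deleted.
\end{theorem}

\begin{remarks}
(i) The orbifold may be nonorientable and may have mirrors, isolated singular
points and rigid cusps. For a finite group $G$ acting smoothly on a closed
hyperbolic manifold, the theorem says that the $G$-invariant hyperbolic metrics
form a contractible space. The case $G=1$ is \cite{G3}.

(ii) If $\cO$ is orientable and singular, the exterior of its singular set is
Haken. That case is within reach of classical methods, although we know of no
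reference. The essential difficulty comes from isolated singular points, which
are cones on the projective plane $P$.

(iii) We overcome it by showing that the concordance group of $P$ is contractible
(Theorem \ref{P}). This gives Hatcher's theorem on the 3-ball equivariantly, for
every finite subgroup of $O(3)$ (Corollary \ref{ball}). Both results appear to be
new. Two-sided projective planes are excluded in \cite{H1} and \cite{I}. Mapping
class groups of manifolds containing them were studied in \cite{KM}, and
one-sided projective planes in $\R P^3$ are the subject of \cite{KL}.

(iv) For closed orbifolds we follow the plan of \cite{BK1}: Ricci flow gives a
hyperbolic metric off finitely many balls, and the balls are then filled in. In
the cusped case we drill out the singular set, as in the proof of the orbifold
theorem \cite{BLP}; compare also \cite{CZ}. The use of disjointly supported moves
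in Proposition \ref{thin} was suggested by the Almgren--Pitts argument in min-max
theory \cite{Pi}.
\end{remarks}

The following example shows what is missing at an isolated singular point.

\begin{example}
Let $H\subset O(3)$ be generated by a rotation. An $H$-equivariant diffeomorphism
of $S^2\times I$ preserves the union of the two vertical arcs fixed by $H$. These
can be drilled out, and the quotient of what remains is Haken. If instead
$H=\{\pm1\}$, the quotient is $P\times I$ and there is no preferred arc. We will
show that every compact family of projective planes in $P\times\R$ can be moved
so that each member crosses some vertical line just once. Such lines take the
place of the fixed arcs.

The group $\{\pm1\}$ does occur. Let $W$ be the reflection group of the
right-angled dodecahedron, and let $w\in W$ be the product of the three
reflections at a vertex. The torsion in $\Gamma=\langle w\rangle[W,W]$ consists of
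conjugates of $w$, so all singular points of $\HH^3/\Gamma$ are cones on $P$.
\end{example}

Everything below is smooth, and spaces of maps carry the compact-open $C^\infty$
topology. Mirrors are not counted as boundary. For a good orbifold $\tilde
X/\Gamma$, the diffeomorphism group is the normalizer of $\Gamma$ in $\Diff(\tilde
X)$ modulo $\Gamma$. Two diffeomorphisms of a hyperbolic orbifold are
\emph{homotopic} if they induce the same outer automorphism of $\Gamma$. A
superscript $H$ denotes $H$-equivariant maps. From now on \emph{equivalence} means
weak homotopy equivalence and \emph{contractible} means weakly contractible. We
use freely the parametrized forms of isotopy extension and of the uniqueness of
collars and tubular neighborhoods. Their usual proofs, carried out with invariant
metrics, apply to finite group actions and to orbifolds.

\begin{definition}\label{def}
Let $F$ be a compact surface or a closed 2-orbifold. The \emph{concordance group}
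$C(F)$ consists of the diffeomorphisms of $F\times I$ that are the identity near
$F\times0\cup\partial F\times I$. Let $\cS(F)$ be the space of surfaces in
$F\times\R$ that are isotopic to $F\times 0$ relative to a neighborhood of the
boundary.
\end{definition}

The group $C(F)$ is contractible if and only if $\cS(F)$ is. To see this,
identify $\R$ with $(0,\infty)$, sending $0$ to $1$. The embeddings $e\colon
F\times I\to F\times[0,\infty)$ that are the identity near $F\times0\cup\partial
F\times I$ form a contractible space, and $e\mapsto e(F\times1)$ is a fibration
onto $\cS(F)$ with fiber $C(F)$.

We collect some known results.

\begin{proposition}\label{known}
\begin{enumerate}
\item[(a)] \textup{\cite{Mo}, \cite{Pr}} Let $\cO=\HH^3/\Gamma$ have finite
volume, with metric $g_0$. Let $K(\cO)\cong\Diff(\HH^3)^\Gamma$ be the group of
diffeomorphisms homotopic to the identity. Then $\Isom(\cO)$ is finite,
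$\Diff(\cO)=K(\cO)\rtimes\Isom(\cO)$, and $f\mapsto f^*g_0$ is a homeomorphism
$K(\cO)\to\Hyp(\cO)$.
\item[(b)] \textup{\cite{EE}} Let $E$ be a closed spherical \textup{(}resp.\
Euclidean\textup{)} $2$-orbifold. The inclusion of its isometry \textup{(}resp.\
affine\textup{)} group in $\Diff(E)$ is an equivalence. Every finite subgroup of
$\Diff(E)$ is conjugate into this group by a diffeomorphism isotopic to the
identity.
\item[(c)] \textup{\cite{H1}, \cite{H2}, \cite{I}} If $F\ne P$ is a compact
connected surface, then $C(F)$ is contractible.
\item[(d)] \textup{\cite[Theorems E and H, and \S2]{DL}} A finite group acting
smoothly on a closed hyperbolic $3$-manifold preserves a hyperbolic metric. A
finite group action on $D^3$ is conjugate to an orthogonal one. An equivariant
diffeomorphism between the boundaries of two orthogonal actions on $D^3$ extends
equivariantly over $D^3$.
\end{enumerate}
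\end{proposition}

In (a), continuity of the inverse is the continuous dependence of the developing
map on the metric. Part (b) is uniformization with parameters, applied to the
contractible space of invariant conformal structures on the universal cover. Part
(c) for $S^2$ is a form of the Smale conjecture. For aspherical $F$ it follows
from the fibration $\Diff_\partial(F\times I)\to C(F)\to\Diff_\partial(F)$, since
the fiber and base are equivalent to the corresponding spaces of homotopy
equivalences.

By (a), Theorem \ref{main} amounts to the contractibility of $K(\cO)$. We begin
with the case omitted in (c). For $x\in P$ write $L_x=\{x\}\times\R$, and call
this a \emph{vertical line}.

\begin{proposition}\label{thin}
Let $Z\subset P$ be finite, let $x\in Z$, and let $n\ge2$. Suppose that every
member of a compact set $\cK\subset\cS(P)$ meets $L_x$ transversely in exactly
$n$ points. Then there are a finite set $Z'\subset P$ and an isotopy $\Theta_t$
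of $P\times\R$, with compact support disjoint from $Z\times\R$, such that for
each $S\in\cK$ the surface $\Theta_1(S)$ meets some $L_y$, $y\in Z'$,
transversely in fewer than $n$ points.
\end{proposition}

\begin{proof}
Let $\ell_\theta$, $\theta\in\R/\pi\mathbb Z$, be the projective lines through
$x$. Any two meet only at $x$. Fix $S\in\cK$. Apply Sard's theorem to the
function $\theta$ on $S\setminus L_x$. Since $S$ is transverse to $L_x$, we find
a $\theta$ such that the annulus $\ell_\theta\times\R$ is transverse to $S$ and
$\ell_\theta\cap Z=\{x\}$. Cut this annulus along $L_x$. We obtain a strip, which
$S$ meets in a compact 1-manifold with $n$ endpoints on each edge.

Let $k$ be the number of arcs joining the two edges. We claim that $k<n$.
Otherwise these arcs, being disjoint, join the $i$th endpoint from the bottom on
one edge to the $i$th on the other. They close up to $n\geq2$ disjoint circles in
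$S$, each homotopic to $\ell_\theta$ and hence essential in $S$. But any two
essential circles in a projective plane intersect.

The other components are circles, which bound discs, and arcs with both ends on
one edge, which cut off discs. All these discs can be avoided on the way from the
bottom of the strip to the top. So the open strip
$(\ell_\theta\setminus\{x\})\times\R$ contains a properly embedded line $\lambda$
that meets $S$ transversely in $k$ points and agrees with some $L_y$ outside a
compact set. A compactly supported isotopy of the open strip carries $\lambda$ to
$L_y$.

The property of meeting $\lambda$ transversely in fewer than $n$ points persists
when $S$ is perturbed and when $\lambda$ is rotated slightly about $L_x$. Hence
$\cK$ is a finite union of compact sets $\cK_j$, with lines
$\lambda_j\subset\ell_{\theta_j}\times\R$ as above such that $\lambda_j$ has this
property for all $S\in\cK_j$. After small rotations we may assume that the
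$\theta_j$ are distinct, while still $\ell_{\theta_j}\cap Z=\{x\}$.

The isotopies taking $\lambda_j$ to vertical lines $L_{y_j}$ now have pairwise
disjoint compact supports, which miss $Z\times\R$. Extend them to ambient
isotopies whose supports have the same properties. Let $\Theta_t$ be their
product and $Z'=\{y_j\}$. Since $\Theta_1(\lambda_j)=L_{y_j}$, we are done.
\end{proof}

\begin{theorem}\label{P}
The space $\cS(P)$ and the group $C(P)$ are contractible. Consequently
$\Diff_\partial(P\times I)\simeq\Omega SO(3)$.
\end{theorem}

\begin{proof}
Let $\cS_n\subset\cS(P)$ be the open set of surfaces that meet some vertical line
transversely in at most $n$ points. By Sard's theorem these sets exhaust
$\cS(P)$. Every member of $\cS(P)$ separates the ends of $P\times\R$, and so
meets every vertical line.

\emph{Step 1. If $n\ge2$, every compact set $\cK\subset\cS_n$ is carried into
$\cS_{n-1}$ by an ambient isotopy.} Write $\cK$ as a union of compact sets
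$\cK_1,\dots,\cK_r$, where the members of $\cK_i$ meet a line $L_{x_i}$
transversely in exactly $n_i\le n$ points. Start with $Z=\{x_1,\dots,x_r\}$ and
treat $i=1,\dots,r$ in turn. If $n_i=n$, apply Proposition \ref{thin} to the
current image of $\cK_i$ and the point $x_i$, move the whole family by
$\Theta_t$, and add $Z'$ to $Z$. Each isotopy is stationary near the lines over
the current set $Z$. It therefore preserves both the hypotheses needed later and
the conclusions already reached.

\emph{Step 2. The space $\cS_1$ is contractible.} For a finite nonempty set
$Z\subset P$, let $U_Z$ be the set of $S\in\cS(P)$ that meet each $L_x$, $x\in
Z$, transversely in one point. The open sets $U_{\{x\}}$ cover $\cS_1$, and their
finite intersections are the nonempty sets $U_Z$. So it suffices to show that
each $U_Z$ is contractible.

Consider a compact family in $U_Z$. Over small discs about the points of $Z$,
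each member is the graph of a function $\varphi$. Take a cutoff function $\beta$
supported in these discs and equal to $1$ near $Z$. The shears
$(p,t)\mapsto(p,t-s\beta(p)\varphi(p))$, $0\le s\le1$, deform the family within
$U_Z$ until every member agrees with $P\times0$ over a fixed neighborhood of $Z$.
Remove from $P$ smaller open discs about the points of $Z$, leaving $P'$. For a
member $S$, put $S'=S\cap(P'\times\R)$.

We claim that $S'\in\cS(P')$. The projection $q\colon S'\to P'$ is a
diffeomorphism on the boundary. Lift $q$ to the cover of $P'$ corresponding to
$q_*\pi_1S'$. The lift is injective on the boundary, so it has nonzero degree
mod $2$ and maps $\partial S'$ onto the boundary of the cover. The cover is
therefore trivial. Thus $q_*$ is a surjection between free groups of the same
finite rank, hence an isomorphism. It follows that $S'$ is incompressible and that
$q$ is homotopic rel boundary to a diffeomorphism. In a $P^2$-irreducible
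manifold, two-sided incompressible surfaces that are homotopic rel boundary are
isotopic rel boundary (\cite[\S5]{W}, \cite{He}). This proves the claim.

Now $\cS(P')$ is contractible by Proposition \ref{known}(c), and it maps into
$U_Z$ by putting back the horizontal discs. So the family is null-homotopic in
$U_Z$.

By Step 1 every map of a sphere into $\cS(P)$ is homotopic into $\cS_1$, and by
Step 2 it is null-homotopic. Hence $\cS(P)$ and $C(P)$ are contractible. The last
assertion follows from the fibration $C(P)\to\Diff(P)\simeq SO(3)$.
\end{proof}

\begin{corollary}\label{ball}
\textup{(a)} If a finite group $H$ acts effectively on a closed connected surface
$F$, then $C(F/H)=C(F)^H$ is contractible.

\textup{(b)} For every finite $H\subset O(3)$, the group $\Diff_\partial(D^3)^H$
is contractible.
\end{corollary}

\begin{proof}
(a) If the action is free, apply Proposition \ref{known}(c) or Theorem \ref{P} to
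$F/H$. Otherwise we remove the singular set in two steps. First let $Z$ be the
finite set of points fixed by a nontrivial rotation. Every equivariant
concordance preserves $Z\times I$ and induces an automorphism of its normal
bundle. The equivariant automorphisms of this bundle that are the identity near
$Z\times0\cup\partial Z\times I$ form a contractible group. Indeed, this group
fibers over $C(Z/H)$, which is contractible for $\dim Z\le1$ by \cite{Sm}, and the
fiber is a space of paths with fixed initial point. By uniqueness of tubular
neighborhoods, $C(F)^H\simeq C(F')^H$, where $F'$ is the exterior of $Z$.

The singular set of $F'$ is a properly embedded 1-manifold, made up of fixed
curves of reflections. The same argument removes it and leaves a surface $F''$
on which $H$ acts freely. Each component of $F''/H$ has nonempty boundary, so
$C(F'')^H=C(F''/H)$ is contractible by Proposition \ref{known}(c).

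(b) The restriction map $\Diff(D^3)^H\to\Emb(\frac12D^3,\Int D^3)^H$ is a
fibration. Its fiber is equivalent to $C(S^2)^H$, which is contractible by (a).
The base is equivalent to $O(3)^H$: move the image of the origin to the origin
within the fixed subspace of $H$, linearize, and use polar decomposition. So
$O(3)^H\to\Diff(D^3)^H$ is an equivalence. So is $O(3)^H\to\Diff(S^2)^H$, by
Proposition \ref{known}(b). Hence the fiber $\Diff_\partial(D^3)^H$ of
$\Diff(D^3)^H\to\Diff(S^2)^H$ is contractible.
\end{proof}

The next proposition is all that we need from the theory of singular Ricci flows.

\begin{proposition}[{\cite[\S6]{BK1}}]\label{BK}
Let $(N,g_0)$ be a closed orientable hyperbolic $3$-manifold. To each Riemannian
metric $g$ on $N$ one can assign an open set $W_g\subset N$ and a metric $h_g$ on
$W_g$ with the following properties.
\begin{enumerate}
\item[(a)] $(W_g,h_g)$ is isometric to the complement of a finite set in
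$(N,g_0)$.
\item[(b)] If $g_j\to g$, then each compact subset of $W_g$ lies in $W_{g_j}$ for
large $j$, and $h_{g_j}\to h_g$ smoothly on it.
\item[(c)] If $g$ is hyperbolic, then $(W_g,h_g)=(N,g)$.
\item[(d)] Every isometry of $g$ preserves $W_g$ and $h_g$.
\end{enumerate}
\end{proposition}

Here $h_g$ is the rescaled long-time limit of the singular Ricci flow starting at
$g$, carried back to time zero along the time vector field. Property (d) holds
because this construction involves no choices, and isometries of $g$ extend to
the flow by the uniqueness theorem of \cite{BK2}.

\begin{theorem}\label{closed}
If $\cO$ is a closed hyperbolic $3$-orbifold, then $\Hyp(\cO)$ is contractible.
\end{theorem}

\begin{proof}
By Selberg's lemma $\cO=N/G$, where $(N,g_0)$ is a closed orientable hyperbolic
manifold and $G$ is a finite group of isometries. Let $D$ be a disc and let
$g_u$, $u\in\partial D$, be a family of $G$-invariant hyperbolic metrics on $N$.
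By convexity it extends to a family of $G$-invariant Riemannian metrics $g_u$,
$u\in D$. Write $(W_u,h_u)$ for the output of Proposition \ref{BK}. We will use
the following observation.

\smallskip
$(*)$ \emph{If $B\subset N$ is a finite union of disjoint balls and $\chi\colon
N\setminus\Int B\to N$ is an embedding, then the complement of the image consists
of balls, one for each component of $B$.}
\smallskip

Indeed, each boundary sphere of the image bounds a ball, since $N$ is
irreducible. That ball cannot contain the image, whose fundamental group is
nontrivial and injects into $\pi_1N$ by van Kampen's theorem.

\emph{Step 1. Equivariant embeddings.} Choose an isometry $\chi_u\colon
(N\setminus\Sigma_u,g_0)\to(W_u,h_u)$, with $\Sigma_u$ finite. By $(*)$, the map
$\chi_u$ induces an outer automorphism of $\pi_1N$. After precomposing with an
isometry of $N$, we may assume that this automorphism is trivial. This determines
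$\Sigma_u$ and $\chi_u$. For two choices differ by an isometry between punctured
copies of $N$, and this extends to an isometry of $N$ homotopic to the identity.
By uniqueness and Proposition \ref{BK}(d), the set $\Sigma_u$ is $G$-invariant
and $\chi_u$ is $G$-equivariant.

We claim that $\Sigma=\{(u,p):p\in\Sigma_u\}$ is closed in $D\times N$, and that
$\chi_u$ depends continuously on $u$, smoothly on compact sets off $\Sigma$. Let
$u_j\to u$, and let $A$ be the complement in $N$ of small open balls about the
points of $\Sigma_u$. By Proposition \ref{BK}(b), the maps
$\chi_{u_j}^{-1}\chi_u$ are defined on $A$ for large $j$, and they pull $g_0$
back to metrics converging to $g_0$. By Arzel\`a--Ascoli, each subsequence
subconverges smoothly to a local isometry $A\to N$ inducing the trivial outer
automorphism. A suitable lift of the limit is the restriction of an isometry of
$\HH^3$ that commutes with $\pi_1N$, so the limit is the inclusion. Thus
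$\chi_{u_j}^{-1}\chi_u$ converges to the inclusion on every such $A$, which gives
the claim.

\emph{Step 2. Filling in balls.} A \emph{ball system} is a $G$-invariant finite
union $B$ of disjoint embedded closed metric balls in $(N,g_0)$; it may be empty.
The restriction map
\[
r_B\colon\Diff(N)^G\longrightarrow\Emb(N\setminus\Int B,N)^G
\]
is a fibration. It is onto by $(*)$ and Proposition \ref{known}(d): choose one
ball from each orbit, extend over it equivariantly for its stabilizer, and spread
the extension by $G$. Each fiber is equivalent to a finite product of groups
$\Diff_\partial(D^3)^H$. So the fibers are contractible by Corollary \ref{ball}.

\emph{Step 3. Filling in continuously.} We prove the following by induction on
$k$.

\smallskip
\emph{Let $\Pi\subset D$ be a compact polyhedron of dimension at most $k$, and
let $\Omega$ be an open neighborhood of $\Sigma\cap(\Pi\times N)$ in $\Pi\times
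N$. Then there is a continuous family $\phi_u\in\Diff(N)^G$, $u\in\Pi$, with
$\phi_u(p)=\chi_u(p)$ whenever $(u,p)\notin\Omega$.}
\smallskip

For $k=-1$ there is nothing to prove. Since $\Sigma$ is closed and its fibers are
finite and invariant, we can triangulate $\Pi$ so finely that each $k$-simplex
$\sigma$ has a ball system $B_\sigma$ with
\[
\Sigma\cap(\sigma\times N)\subset\sigma\times\Int B_\sigma,
\qquad \sigma\times B_\sigma\subset\Omega .
\]
Let $\Pi'$ be the $(k-1)$-skeleton. Remove from $\Omega\cap(\Pi'\times N)$ the
finitely many closed sets $\sigma\times(N\setminus\Int B_\sigma)$. What remains
is an open neighborhood of $\Sigma\cap(\Pi'\times N)$, and the inductive
hypothesis applied to it gives $\phi_u$ for $u\in\Pi'$. Over $\partial\sigma$,
this family is a lift through $r_{B_\sigma}$ of
$u\mapsto\chi_u|_{N\setminus\Int B_\sigma}$. By Step 2 the lift extends over
$\sigma$. This completes the induction.

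For $u\in\partial D$, Proposition \ref{BK}(c) shows that $\Sigma_u$ is empty and
$g_u=(\chi_u)_*g_0$. So we may take $\Pi=D$ and $\Omega=\Int D\times N$. Then
$u\mapsto(\phi_u)_*g_0$ extends the given family over $D$ within $\Hyp(\cO)$.
\end{proof}

Proposition \ref{BK} concerns closed manifolds only, and a rigid cusp admits no
Dehn filling. We get around this by changing the orbifold in ways that do not
disturb its diffeomorphism group.

\begin{definition}
A topological group has a \emph{finite model} if it contains a finite subgroup
whose inclusion is an equivalence. This property passes to open subgroups.

A \emph{slope} on a closed Euclidean 2-orbifold $E=\R^2/\Lambda$ is a normal
subgroup $\langle\mu\rangle\subset\Lambda$ generated by a primitive translation.
One exists unless $\Lambda$ contains a rotation of order at least $3$. The action
of $\Lambda/\langle\mu^n\rangle$ on $\R^2/\langle\mu^n\rangle=S^1\times\R$ extends
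linearly to $D^2\times\R$. The quotient is the \emph{tube of order $n$} with
boundary $E$ and \emph{meridian} $\langle\mu\rangle$. Attaching it to a boundary
component $E$ of a 3-orbifold is \emph{filling with order $n$}.
\end{definition}

We use Thurston's Dehn filling theorem in the following form \cite{DM},
\cite[Appendix B]{BP}. Suppose that a compact orientable 3-orbifold has
finite-volume hyperbolic interior, and choose a slope on each boundary component
that has one. Then for all large $n$, filling these slopes with order $n$ gives
an orbifold with finite-volume hyperbolic interior.

\begin{proposition}\label{compare}
Let $X$ and $X'$ be compact $3$-orbifolds related in one of these ways.
\begin{enumerate}
\item[(a)] $X'=X\setminus\Int V$, where $V$ is a tubular neighborhood of a finite
set $Z\subset\Int X$.
\item[(b)] $X'=X\setminus\Int V$, where $V\subset\Int X$ is a disjoint union of
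tubes and $Z$ is the union of their cores.
\item[(c)] $X$ is obtained by turning $\partial X'$ into a union $Z$ of mirrors.
\end{enumerate}
Let $\Diff(X,Z)$ be the group of diffeomorphisms preserving $Z$. Let $\Diff_Z(X')$
be the open subgroup of $\Diff(X')$ that preserves $\partial V$ in case
\textup{(a)}, that preserves $\partial V$ with its meridians and their orders in
case \textup{(b)}, and the whole group in case \textup{(c)}. Then $\Diff(X,Z)$
has a finite model if and only if $\Diff_Z(X')$ does.
\end{proposition}

\begin{proof}
In cases (a) and (b), identify a neighborhood of $V$ with the normal bundle of
$Z$. Let $\cA$ be the group of orthogonal automorphisms of this bundle, covering
arbitrary diffeomorphisms of $Z$. Let $\cD$ be the group of diffeomorphisms of
$X$ that agree near $V$ with an element of $\cA$. By uniqueness of tubular
neighborhoods, $\cD\to\Diff(X,Z)$ is an equivalence.

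Restriction identifies $\cD$ with the group of diffeomorphisms of $X'$ that are
products near $\partial V$ and restrict on $\partial V$ to elements of $\cA$. To
see that $\cD\to\Diff_Z(X')$ is an equivalence, it therefore suffices to see that
$\cA$ is equivalent to $\Diff(\partial V)$ in case (a), and to its subgroup
preserving meridians and orders in case (b). In case (a), $\cA=\Isom(\partial V)$
and Proposition \ref{known}(b) applies. In case (b), elements of $\cA$ lift to
maps $(\theta,z)\mapsto(\pm\theta+a(z),b(z))$ of the plane. Straight-line
homotopy to the affine part retracts $\cA$ onto the group of affine maps
preserving meridians and orders, and Proposition \ref{known}(b) applies again.

Finally, a finite subgroup of either group can be conjugated into $\cD$ by an
element of the identity component. For $\Diff(X,Z)$, use the tubular neighborhood
given by an invariant metric. For $\Diff_Z(X')$, make the action on $\partial V$
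isometric or affine by Proposition \ref{known}(b), and choose an invariant
collar. So a finite model of either group gives one of $\cD$, and hence one of
the other group.

Case (c) is the same, with $\cD$ the group of diffeomorphisms that are products
in a collar of $\partial X'$.
\end{proof}

Let $M$ be a compact, connected, orientable 3-orbifold whose boundary consists of
turnovers, that is, of spheres with three cone points. Let $Y$ be the exterior of
its singular graph. Then $\partial Y$ consists of a torus around each singular
circle, an annulus around each edge, and a surface $R$. The surface $R$ has one
component, a pair of pants, for each vertex and for each component of $\partial
M$.

\begin{proposition}\label{Q}
Suppose that $\partial M\neq\emptyset$ and that $\Int M$ is hyperbolic of finite
volume. Then the double $Q$ of $Y$ along $R$ has finite-volume hyperbolic
interior.
\end{proposition}

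\begin{proof}
The boundary of $Q$ is a nonempty union of tori. By Thurston's hyperbolization
theorem \cite{T}, it suffices to show that $Q$ is irreducible, that its
incompressible tori are boundary parallel, and that it is not Seifert fibered. We
use that $M$ is irreducible and atoroidal \cite{BMP}. Thus a nonsingular sphere
in $M$ bounds a nonsingular ball, and a sphere with two cone points bounds a ball
whose singular set is an unknotted arc. Also, since $\partial M$ has no tori,
every nonsingular torus compresses along a disc with at most one cone point.

In particular $Y$ is irreducible. Every essential simple closed curve in $R$ is a
meridian of an edge, and is nontrivial in $\pi_1M$. So $R$ is incompressible and
$Q$ is irreducible. Let $T\subset Q$ be an incompressible torus, isotoped to meet
$R$ in as few circles as possible.

Suppose that $T\subset Y$. Then $T$ compresses in $M$ along a disc with exactly
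one cone point. The resulting sphere bounds a ball $B$ with unknotted singular
arc. If $B$ contained the compressing 2-handle, then removing that handle would
leave a nonsingular solid torus bounded by $T$, which is impossible. So $B$ and
the handle together form a solid torus with singular core, and $T$ is parallel to
a component of $\partial Q$.

Otherwise $R$ cuts $T$ into annuli, each lying in a copy of $Y$ and bounded by
meridians. Let $A$ be one of them. Cap off $A$ by two disjoint discs with one
cone point each, lying outside $Y$, near a vertex or in an external collar of
$\partial M$. The resulting sphere bounds a ball whose singular set is an
unknotted arc. This arc contains no vertex, so both components of $\partial A$
encircle the same edge. If they lie at the same end of the edge, then $A$ is
parallel into $R$, contrary to minimality. So they lie at opposite ends, and $A$
is parallel to the annulus around the edge. Adjacent annuli share a meridian, and
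a meridian determines its edge. Hence $T$ is homotopic into one component of
$\partial Q$, and so is boundary parallel \cite{W}.

If $Q$ were Seifert fibered, the incompressible union of pairs of pants $R$ would
be isotopic to a horizontal surface. Then $Y$ would be an $I$-bundle, and a
component of $R$ would carry a subgroup of index at most two in $\pi_1Y$. But
$\pi_1Y$ maps onto the lattice $\pi_1M$, in which each component of $R$ carries a
finite or virtually abelian group.
\end{proof}

A cusped orbifold $\cO$ can be written as $X\cup(\partial X\times[0,\infty))$,
with $X$ compact, so that $\Isom(\cO)$ preserves $X$ and the coordinate in
$[0,\infty)$. We call $X$ a \emph{compact core}.

\begin{theorem}\label{core}
If $X$ is a compact core of a cusped hyperbolic $3$-orbifold $\cO$ of finite
volume, then $\Isom(\cO)\to\Diff(X)$ is an equivalence.
\end{theorem}

\begin{proof}
Let $K\subset\Diff(X)$ be the open subgroup inducing the trivial outer
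automorphism of $\Gamma=\pi_1X$. By Mostow--Prasad rigidity
$\Diff(X)=K\rtimes\Isom(\cO)$, so we must show that $K$ is contractible.

We first show that $K$ has a finite model. A closed orbifold that is finitely
covered by a hyperbolic orbifold is itself hyperbolic, by Selberg's lemma and
Proposition \ref{known}(d). Its diffeomorphism group then has a finite model, by
Theorem \ref{closed}. Below, each set $Z$ to which we apply Proposition
\ref{compare} is a union of singular strata, so that the group preserving it is
open.

Choose a slope on each component of $\partial X$ that has one, and fill these
slopes with a large order to obtain $X_1$. Elements of $K$ preserve every
boundary component and every slope. By Proposition \ref{compare}(b), it suffices
to show that $\Diff(X_1)$ has a finite model. Let $M$ be $X_1$ if this is
orientable, and its orientation cover otherwise. By the Dehn filling theorem
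$\Int M$ is hyperbolic, and $\partial M$ consists of turnovers. If $\partial
M=\emptyset$ we are done. Otherwise make three more changes.
\begin{itemize}
\item Remove from $X_1$ neighborhoods of the points whose local group has
noncyclic rotation subgroup, obtaining $X_2$. These points are the images of the
vertices of $M$.
\item Turn $\partial X_2$ into mirrors, obtaining a closed orbifold $X_3$. The
rotation axes of $X_2$ form a closed 1-dimensional suborbifold $Z$ of $X_3$.
\item Remove tubes about $Z$ and fill their meridians with a large order $n$,
obtaining a closed orbifold $X_4$.
\end{itemize}
Remove the vertex neighborhoods from $M$ and double along the whole boundary. The
result is a cover of $X_3$ of degree $2$ or $4$. Its singular set is the preimage
of $Z$, with exterior the manifold $Q$ of Proposition \ref{Q}. The meridians of
$Z$ lift to meridians of this link, so $X_4$ is covered by the filling of $Q$
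with order $n$. For large $n$ that filling is hyperbolic. Hence $\Diff(X_4)$ has
a finite model.

Now go backwards, using Proposition \ref{compare} and passing to open subgroups.
By case (b), the group of diffeomorphisms of the exterior of $Z$ that preserve
the meridians has a finite model. By case (b) again, so does $\Diff(X_3,Z)$. This
contains the group preserving the new mirrors as an open subgroup. So
$\Diff(X_2)$ has a finite model by case (c), and $\Diff(X_1)$ has one by case
(a).

Thus $K$ has a finite model $\Phi$, and it remains to see that $\Phi$ is trivial.
Let $\phi\in\Phi$, and let $\tilde\phi$ be its lift to the universal cover that
commutes with $\Gamma$. As $\Gamma$ has trivial center, $\tilde\phi$ has finite
order. It preserves each boundary plane, and there it commutes with a lattice of
translations. So it covers a periodic diffeomorphism of a torus that acts
trivially on $\pi_1$. This is a translation of an invariant flat metric. Having
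finite order, $\tilde\phi$ is therefore the identity on the plane. A periodic
diffeomorphism of a connected manifold that fixes a boundary component pointwise
is the identity. Hence $\phi=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{known}(a), statements (i) and (iii) are equivalent and imply
(ii). If $\cO$ is closed, (iii) is Theorem \ref{closed}. In that case $K(\cO)$ is
a metrizable Fr\'echet manifold and has the homotopy type of a CW complex
\cite{Pa}, which gives the last sentence of the theorem.

Suppose that $\cO$ has cusps, and put $X(T)=X\cup(\partial X\times[0,T])$. Let
$f_u\in\Diff(\cO)$ be a family over a disc $D$, with $f_u\in\Isom(\cO)$ for
$u\in\partial D$. We deform it into $\Isom(\cO)$ rel $\partial D$. Choose $T$ so
large that $X\subset f_u(\Int X(T))$ for all $u$. Then $f_u(\partial X(T))$ has
one component in each cusp $E\times(0,\infty)$. Write $E=T^2/H$. The component
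lifts to an incompressible torus in $T^2\times[0,\infty)$, which cobounds a copy
of $T^2\times I$ with $T^2\times0$ \cite{W}. A finite group acting on $T^2\times
I$ and preserving each end preserves a product structure \cite[Theorem 8.1]{MSc}.
So the component belongs to $\cS(E)$.

By Corollary \ref{ball}(a), $\cS(E)$ is contractible. By isotopy extension we may
therefore deform the family rel $\partial D$ until every $f_u$ preserves $X(T)$.
By uniqueness of collars we may further arrange that every $f_u$ is a product on
$\partial X\times[T,\infty)$. The group of such diffeomorphisms is equivalent to
$\Diff(X(T))$, and Theorem \ref{core} finishes the deformation.
\end{proof}

Theorem \ref{main} determines the weak homotopy type of the space of smooth
finite group actions on a closed hyperbolic manifold.

\begin{corollary}
For a closed hyperbolic $3$-manifold $N$ and a finite group $G$, the inclusion
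\[
\Hom(G,\Isom(N))\longrightarrow\Hom(G,\Diff(N))
\]
is a weak homotopy equivalence. In particular, every component of the space of
smooth $G$-actions on $N$ is weakly contractible and contains exactly one
isometric action.
\end{corollary}

\begin{proof}
The projection $\Diff(N)\to\Isom(N)$ retracts the right side onto the left side,
which is a finite set. Consider the fiber over an isometric action $\rho$. By
Proposition \ref{known}(a) and (d), $K(N)$ acts transitively on this fiber by
conjugation. The orbit map has local sections, given by the center of mass
construction of \cite{GK}. The stabilizer of $\rho$ is $K(N/\rho(G))$. Both
groups are contractible by Theorem \ref{main}, so the fiber is contractible.
\end{proof}

\begin{remark}[Why the manifold case is not enough]
The space $\Hyp(N/G)$ is the fixed set of $G$ in $\Hyp(N)$, and $\Hyp(N)$ is
contractible by \cite{G3}. In infinite dimensions this alone says nothing about
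the fixed set. For any complex $A$, the join of $A$ with $S^\infty$ is
contractible and carries an involution with fixed set $A$.
\end{remark}

\begin{remark}[What is not proved]
We have worked with smooth maps throughout and make no claim about homeomorphism
groups of orbifolds. Nor do we treat spherical orbifolds in general. Corollary
\ref{ball} supplies the local input there too, but Proposition \ref{BK} would
have to be replaced by an equivariant analysis of Ricci flow on $S^3$ at
extinction.
\end{remark}

\end{document}
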